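\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}
\pagestyle{plain}

\title{Antidiagonal degenerations of nilpotent orbit closures and jet schemes}
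\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Weyman (1989) found equations for the closures of nilpotent conjugacy classes of
matrices. Ko\v{s}ir and Sethuraman (2005) found Gr\"obner bases for some jet
schemes of determinantal varieties. We give explicit Gr\"obner bases, in every
characteristic, for all nilpotent orbit closures in $\mathfrak{gl}_n$ and for all
irreducible components of all jet schemes of generic determinantal varieties. Both
families are defined by northwest rank conditions on a periodic matrix, and we
treat arbitrary conditions of this kind. The initial ideals are squarefree and are
described by antidiagonals on a cylinder, which extends the Gr\"obner basis
theorem of Knutson and Miller (2005). Two steps of the proof resemble devices in Klein's
work on matrix Schubert varieties (2023): merging overlapping minors into one
determinant, and removing one corner at a time.
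\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Knutson and Miller \cite{KM} showed that the minors expressing northwest rank
conditions on a generic matrix form a Gr\"obner basis under any antidiagonal term
order. Their theorem turns questions about bases, Hilbert series and equivariant
classes of matrix Schubert varieties into questions about a simplicial complex.
Two other classical families are also defined by rank conditions, but on matrices
in which the same variable occurs many times.

The first family consists of the varieties of $n\times n$ matrices $Z$ satisfying
$\rank Z^k\le r_k$ for all $k$. It contains the rank varieties of Eisenbud and
Saltman \cite{ES} and, in particular, the closures of the nilpotent conjugacy
classes. The search for their equations goes back at least to De Concini and
Procesi \cite{DP}. Strickland \cite{Str} treated the case $Z^2=0$, and Weyman
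\cite{Wey} found generators in general in characteristic zero. See \cite{MWY} for
related reducedness results in all characteristics.

The second family consists of the components of the jet schemes of determinantal
varieties, which were classified by Docampo \cite{Doc}. Ko\v{s}ir and Sethuraman
gave Gr\"obner bases for jets of maximal minors \cite{KS1} and for first order
jets of $2$-minors \cite{KS2}. The initial complex in the latter case was studied
in \cite{Jon,GJS}, and Chen, Xu and Zuo \cite{CXZ} treated second order jets of
$2\times n$ matrices. Recently, Xu and Zuo \cite{XZ} determined the Hilbert series
of the principal component in general. To our knowledge, the following problem has
remained open for both families outside of special cases.

\begin{problem}\label{prob}
Find Gr\"obner bases and initial ideals for the prime ideals of all nilpotent
orbit closures in $\mathfrak{gl}_n$, and of all components of jet schemes of
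generic determinantal varieties.
\end{problem}

We solve Problem \ref{prob} in Corollaries \ref{cor:nilpotent} and
\ref{cor:jets}. Both are cases of one theorem about monic polynomial matrices
\[
M=M_0+M_1t+\dots+M_{N-1}t^{N-1}+t^N\mathrm{Id}.
\]
Arrange the coefficients of $M$ in a block Hankel matrix $H(M)$, and let $V_r$ be
the set on which the northwest submatrices of $H(M)$ have ranks bounded by a
function $r$. A \emph{twisted minor} is a coefficient, with respect to the
variables $y_1,y_2,\dots$, of a minor of
\[
H\left(\frac{M}{1-y_1t-y_2t^2-\cdots}\right).
\]
In Section \ref{sect:prelim} we attach to $r$ a set $\cG_r$ of twisted minors and
a simplicial complex $\Delta_r$, defined by bounding lengths of antidiagonals.

\begin{theorem}\label{thm:main}
For every rank bound $r$ and over every algebraically closed field, $\cG_r$ is a
Gr\"obner basis of the vanishing ideal $I_r$ of $V_r$ under the term order of
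Subsection \ref{subsect:order}. The initial ideal of $I_r$ is the Stanley--Reisner
ideal of $\Delta_r$.
\end{theorem}

The twisted minors have integer coefficients, so over any field they form a
Gr\"obner basis of a radical ideal. The basis $\cG_r$ is highly redundant, and we
do not determine a minimal one.

Our argument has parallels with Klein's proof \cite{Kle} of the conjecture of Hamaker,
Pechenik and Weigandt on CDG generators. Klein works in a matrix whose dominant
part has been set to zero and inducts by removing a corner box. When the leading
terms of two minors overlap, she merges the minors into one determinant whose
leading term is their least common multiple \cite[Section 3.2]{Kle}. The matrix
$H(M)$ has a periodic staircase of zeros as its dominant part, and here an
antidiagonal can overlap \emph{itself}. Its minor then has a leading term that is
not squarefree. Twisted minors carry out a similar merging in this situation: their
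leading terms contain each repeated variable once. Our corner induction differs
from hers. Klein uses a southeast corner and the liaison criterion of \cite{KR}. We
use a corner next to the dominant part, whose variable is smallest in a reverse
lexicographic order. This is the direction taken by Hochster and Eagon \cite{HE},
by Knutson's co-transition \cite{Knu22}, and by Marberg and Pawlowski \cite{MP}.
Liaison itself plays no role below.

Several other results are close to ours. Leading terms of coefficients of minors
of polynomial matrices were computed by Sottile and Sturmfels \cite{SS}. Linshaw
and Song \cite{LS} gave standard monomial bases for the untruncated arc spaces of
determinantal varieties. Elek and Huang \cite{EH} gave Gr\"obner bases for affine
Kazhdan--Lusztig ideals in Bott--Samelson coordinates on finite-dimensional
Schubert cells. Frobenius splitting, which is available for nilpotent orbits by
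\cite{MvdK}, is another source of squarefree initial ideals \cite{Knu09}; we do
not use it. Finally, the uncrossing in Lemma \ref{lem:sign} is a standard argument
in last passage percolation, and the potentials in Proposition \ref{prop:lead}
come from duality for the assignment problem.

\bigskip

\textbf{The structure of this paper:} Section \ref{sect:prelim} introduces
$\cG_r$ and $\Delta_r$ and shows that $\cG_r\subseteq I_r$. Section
\ref{sect:lead} shows that each nonface of $\Delta_r$ is divisible by the leading
term of an element of $\cG_r$. Section \ref{sect:standard} shows that no monomial
supported on a face lies in the initial ideal, which completes the proof of
Theorem \ref{thm:main}. Section \ref{sect:apps} applies the theorem to nilpotent
orbits and to jets.

\section{Preliminaries}\label{sect:prelim}

Fix an algebraically closed field $\kk$ and integers $n,N\ge1$. We write
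$[n]=\{1,\dots,n\}$ and $\mathcal{O}=\kk[[t]]$.

\subsection{Periodic rank conditions}

Write $M\in\Mat_n(\mathcal O)$ as $\sum_sM_st^s$ with $M_s=(z^{(s)}_{ij})$, and
put $M_s=0$ for $s<0$. A \emph{cell} is a pair $(a,b)\in\ZZ^2$. The row index $a$
increases to the south, and the column index $b$ increases to the east. If
$a=i+np$ and $b=j+nq$ with $i,j\in[n]$, we call $p+q$ the \emph{level} of $(a,b)$
and set
\[
H(M)(a,b)=z^{(p+q)}_{ij}.
\]
Two cells of nonnegative level carry the same variable exactly when they differ by
a power of the translation $\tau(a,b)=(a-n,b+n)$.

The \emph{corner} $(A,B)$ is the set of cells $(a,b)$ with $a\le A$ and $b\le B$.
It contains finitely many cells of nonnegative level. Let $\rank_M(A,B)$ be the
rank of $H(M)$ on this corner. For example, after deleting zero rows and columns,
the corner $(n,3n)$ is
\[
\begin{bmatrix}0&0&M_0\\0&M_0&M_1\\M_0&M_1&M_2\end{bmatrix}.
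\]
In general, $\rank_M(n,kn)$ is the rank of multiplication by $M$ on the vector
space $(\mathcal O/t^k)^n$.

Let $\cS$ be the affine space of matrices with $M_N=\mathrm{Id}$ and $M_s=0$ for
$s>N$. A cell or a variable is \emph{low} if its level is in $\{0,\dots,N-1\}$,
and \emph{deep} if its level is at least $N$. The coordinate ring $R$ of $\cS$ is
the polynomial ring in the low variables. A \emph{rank bound} is any function
$r:\ZZ^2\to\ZZ_{\ge0}\cup\{\infty\}$. We set
\[
X_r=\{M\in\Mat_n(\mathcal O)\mid\rank_M\le r\},\qquad V_r=X_r\cap\cS,
\]
and let $I_r\subseteq R$ be the vanishing ideal of $V_r$.

Let $\cB$ be the group of pairs $(g,h)\in\GL_n(\mathcal O)^2$ with $g(0)$ lower
triangular and $h(0)$ upper triangular. The map $M\mapsto gMh$ multiplies $H(M)$
on the left by a lower triangular $\ZZ\times\ZZ$ matrix, and on the right by an
upper triangular one. These matrices depend only on $g$ and $h$ and have nonzero
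diagonal entries. In particular, $\rank_{gMh}=\rank_M$.

\subsection{Twisted minors}

Let $y_1,y_2,\dots$ be indeterminates, and let
\[
H^y=H\bigl(M/(1-y_1t-y_2t^2-\cdots)\bigr).
\]
Explicitly,
\begin{equation}\label{eq:twist}
H^y(a,b)=\sum_{k\ge0}\ \sum_{w_1,\dots,w_k\ge1}y_{w_1}\cdots y_{w_k}\,
H(M)\bigl(a,\,b-n(w_1+\dots+w_k)\bigr).
\end{equation}

\begin{definition}
Let $\ba$ and $\bb$ be increasing sequences of $D\ge1$ integers. Let $\kappa$ be a
finite multiset of positive integers, possibly empty, and let $\ell(\kappa)$ be
its number of elements. The \emph{twisted minor} $P_{\ba,\bb,\kappa}$ is the
coefficient of $\prod_{w\in\kappa}y_w$ in the minor of $H^y$ with rows $\ba$ and
columns $\bb$. Its restriction to $\cS$ is $\overline P_{\ba,\bb,\kappa}\in R$.

The set $\cG_r$ consists of the nonzero $\overline P_{\ba,\bb,\kappa}$ for which
some corner $(A,B)$ contains $\ba\times\bb$ and satisfies
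\[
D+\ell(\kappa)>r(A,B).
\]
\end{definition}

For $\kappa=\emptyset$ these are the ordinary minors of size greater than
$r(A,B)$. Each element of $\kappa$ allows the size to drop by one.

\begin{lemma}\label{lem:vanish}
We have $\cG_r\subseteq I_r$.
\end{lemma}

\begin{proof}
Let $M\in X_r$ and fix a corner $(A,B)$. For $b\le B$, let $v_b$ be column $b$ of
$H(M)$, restricted to the rows $a\le A$. These vectors span a space $W$ of
dimension $d\le r(A,B)$. The operator $(Tv)(a)=v(a-n)$ sends $v_b$ to $v_{b-n}$,
so it acts nilpotently on $W$. Put $Y=\sum_wy_wT^w$. By \eqref{eq:twist}, column
$b$ of $H^y$ on these rows is $(1-Y)^{-1}v_b$.

If $D>d$, every $D$-minor of $H^y$ in the corner vanishes. Suppose $D\le d$. Since
$\det(1-Y)=1$, Jacobi's identity shows that the $D$-minors of $(1-Y)^{-1}$ on $W$
are, up to sign, $(d-D)$-minors of $1-Y$. They have degree at most $d-D$ in the
$y_w$. The same therefore holds for each $D$-minor of $H^y$ in the corner. Hence
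$P_{\ba,\bb,\kappa}(M)=0$ when $\ell(\kappa)>d-D$.
\end{proof}

\subsection{The term order and the complex}\label{subsect:order}

Order the variables $z^{(s)}_{ij}$ lexicographically by $(s,i,j)$, so that
$z^{(0)}_{11}$ is smallest. Equivalently, order them by the integer $n^2s+ni+j$.
As a function of the cell, this integer is
\[
\iota(a,b)=na+\theta(b),\qquad\text{where }\theta(j+nq)=j+n^2q
\text{ for }j\in[n].
\]
It is $\tau$-invariant and strictly increasing in each of $a$ and $b$.

For monomials in the low and deep variables, write $\mu\succ\nu$ if $\mu$ has the
smaller exponent at the smallest variable where the two differ. Multiplying a
monomial by a variable lowers it in this order. So does replacing one of its
variables by a smaller one. The \emph{low part} of a monomial is the product of
its low factors. If $\mu\succeq\nu$, then their low parts satisfy the same
inequality.

Grade $R$ by $\deg z^{(s)}_{ij}=N-s$. Our term order on $R$ compares degrees first
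and breaks ties by $\succ$. We write $LT$ for leading terms and initial ideals.
Every $\overline P_{\ba,\bb,\kappa}$ is homogeneous, because in all terms of
$P_{\ba,\bb,\kappa}$ the $D$ factors have the same total level. The ideal $I_r$ is
homogeneous too, because $M(t)\mapsto c^NM(t/c)$ only rescales the rows and
columns of $H(M)$.

An \emph{antidiagonal} is a set of cells that can be listed so that each is
strictly north and strictly east of the one before. For a set $F$ of low
variables, let $\widehat F$ consist of all cells carrying a variable of $F$,
together with all deep cells. Let $\rho_F(A,B)$ be the largest size of an
antidiagonal of $\widehat F$ in the corner $(A,B)$.

\begin{definition}
The simplicial complex $\Delta_r$ consists of the sets $F$ of low variables with
$\rho_F\le r$. Its Stanley--Reisner ideal $I_{\Delta_r}$ is generated by the
monomials $z_F=\prod_{z\in F}z$ with $F\notin\Delta_r$.
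\end{definition}

\begin{example}
Suppose $r$ is finite only on $[n]\times[n]$. Then the relevant corners contain no
repeated variables and no deep cells, and the twisted minors in them with
$\kappa\ne\emptyset$ are zero. In this case Theorem \ref{thm:main} is the
Gr\"obner basis theorem of \cite{KM} for our term order.
\end{example}

\section{Leading terms of twisted minors}\label{sect:lead}

Throughout this section, fix a set $F$ of low variables and a corner $(A,B)$ with
$\rho_F(A,B)\ge1$.

\subsection{Corner paths}

Draw the cell $(a,b)$ as the unit square centered at $(a,b)$. A \emph{path} moves
along the vertices of these squares by unit steps north, unit steps east, and
diagonal steps northeast across cells of $\widehat F$. Two paths that meet share a
vertex. A \emph{corner path} for $(A,B)$ is a doubly infinite path that arrives
from the far west along the southern edge of row $A$ and leaves to the far north
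along the eastern edge of column $B$.

The cells crossed diagonally by a corner path form an antidiagonal of
$\widehat F$ in the corner, and every such antidiagonal arises in this way. Among
the corner paths with $\rho_F(A,B)$ diagonal steps, choose one, $\Gamma$, that
minimizes the area between itself and the southern and eastern edges of the
corner. Let $C$ be its antidiagonal.

Each column $b\le B$ is crossed by exactly one step of $\Gamma$. Let $m(b)$ be the
row coordinate of the midpoint of that step. The function $m$ is nonincreasing,
and
\begin{equation}\label{eq:cell}
(a,b)\in C\quad\Longrightarrow\quad m(b-1)>m(b)=a>m(b+1),
\end{equation}
where the last inequality is omitted if $b=B$. For $w\ge1$, the translate
$\tau^w\Gamma$ crosses column $b$ at $m_w(b)=m(b-wn)-wn$. Let
\[
\Omega_w=\{b\le B\mid m(b)=m_w(b)\}.
\]
Thus $b\in\Omega_w$ means that the step of $\Gamma$ in column $b$ is the translate
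by $\tau^w$ of its step in column $b-wn$.

\begin{lemma}\label{lem:sign}
If $\Omega_w$ is nonempty, then it is an interval. Moreover, $m(b)>m_w(b)$ for
$b<\min\Omega_w$, and $m(b)<m_w(b)$ for $\max\Omega_w<b\le B$.
\end{lemma}

\begin{proof}
We first show that $\Gamma$ and $\tau^w\Gamma$ coincide between any two common
vertices. If not, there are distinct subpaths $\gamma\subset\Gamma$ and
$\gamma'\subset\tau^w\Gamma$ that have the same endpoints and meet nowhere else.
Since $\widehat F$ is $\tau$-invariant, we obtain a corner path from $\Gamma$ by
replacing $\gamma$ with $\gamma'$. We obtain another by replacing
$\tau^{-w}\gamma'$ with $\tau^{-w}\gamma$. These two replacements change the
number of diagonal steps by opposite amounts, so neither changes it. They also
change the area by opposite nonzero amounts. This contradicts the choice of
$\Gamma$, and it follows that $\Omega_w$ is an interval.

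In the far west, $\Gamma$ is south of $\tau^w\Gamma$. If $m(b)<m_w(b)$ for some
$b<\min\Omega_w$, the paths meet west of the center of column $b$. They also meet
east of it, so $b\in\Omega_w$, a contradiction.

Now suppose $m(b)>m_w(b)$ for some $b$ with $\max\Omega_w<b\le B$. The path
$\Gamma$ goes to the far north along the eastern edge of column $B$, while
$\tau^w\Gamma$ crosses that line. So the paths meet east of the center of column
$b$. They also meet west of it, and again $b\in\Omega_w$.
\end{proof}

\subsection{Merging the repeated variables}

Let $x_1,\dots,x_D$ be the distinct variables, low or deep, carried by $C$. List
the occurrences of each one in $C$ from southwest to northeast. Consecutive
occurrences differ by $\tau^w$ for some $w\ge1$. Define
\begin{itemize}
\item $\ba$ to be the set of rows of the first occurrences,
\item $\bb$ to be the set of columns of the last occurrences, and
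\item $\kappa$ to be the multiset of the exponents $w$, one for each pair of
consecutive occurrences of a variable.
\end{itemize}
Then $\ba\times\bb$ lies in the corner $(A,B)$, and
\begin{equation}\label{eq:count}
D+\ell(\kappa)=|C|=\rho_F(A,B).
\end{equation}
Inequalities such as $\ba'\le\ba$ between increasing sequences are entrywise.

\begin{proposition}\label{prop:lead}
The monomial $x_1\cdots x_D$ occurs in $P_{\ba,\bb,\kappa}$ with coefficient
$\pm1$. If $\ba'\le\ba$ and $\bb'\le\bb$, then every monomial $\nu$ of
$P_{\ba',\bb',\kappa}$ satisfies $\nu\preceq x_1\cdots x_D$.
\end{proposition}

\begin{proof}
Fix $K>D$, and give the cell $(a,b)$ and its variable the weight
$\varphi(a,b)=-K^{-\iota(a,b)}$. The weight of a monomial is the sum of the
weights of its factors. For products of $D$ variables, $\mu\succ\nu$ holds exactly
when $\mu$ has greater weight. Indeed, if they first differ at the index $\iota$,
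then $\mu$ gains at least $K^{-\iota}$ there and loses at most $DK^{-\iota-1}$
afterwards.

\emph{Step 1: potentials.} For real $h$, put
\[
\delta_c(h)=K^{-nh}\bigl(K^{-\theta(c)}-K^{-\theta(c+1)}\bigr).
\]
This is positive and strictly decreasing in $h$, and it satisfies
\[
\delta_c(a)=\varphi(a,c+1)-\varphi(a,c),\qquad
\delta_{c-wn}(h+wn)=\delta_c(h).
\]
Choose a function $\beta$ on the columns $c\le B$ with
\[
\beta(c+1)-\beta(c)=\delta_c\Bigl(\frac{m(c)+m(c+1)}2\Bigr).
\]
It is increasing. For $(a,b)\in C$, set $\alpha(a)=\varphi(a,b)-\beta(b)$. By
\eqref{eq:cell}, the average $(m(c)+m(c+1))/2$ is greater than $a$ when $c<b$, and
less than $a$ when $c\ge b$. So $\varphi(a,c)-\beta(c)$ increases strictly up to
$c=b$ and decreases strictly afterwards. Thus
\begin{equation}\label{eq:dual}
\varphi(a,c)\le\alpha(a)+\beta(c)\quad\text{for all }c\le B,
\end{equation}
with equality only if $c=b$.

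For $w\in\kappa$, the set $\Omega_w$ is nonempty. Put
$S_w(c)=\beta(c)-\beta(c-wn)$. Then
\[
S_w(c+1)-S_w(c)=\delta_c\Bigl(\frac{m(c)+m(c+1)}2\Bigr)
-\delta_c\Bigl(\frac{m_w(c)+m_w(c+1)}2\Bigr).
\]
By Lemma \ref{lem:sign}, this is negative for $c<\min\Omega_w$, zero when
$c,c+1\in\Omega_w$, and positive for $c\ge\max\Omega_w$. Hence $S_w$ attains its
minimum $s_w$ on the columns $c\le B$ exactly on $\Omega_w$.

\emph{Step 2: an upper bound.} By \eqref{eq:twist}, $P_{\ba',\bb',\kappa}$ is a
signed sum of terms obtained as follows. Each column in $\bb'$ makes a sequence of
jumps of the form $c\mapsto c-wn$, and the multiset of all the lengths $w$ used is
$\kappa$. The final columns are matched with the rows in $\ba'$, and the
corresponding entries of $H(M)$ are multiplied.

A jump of length $w$ lowers $\beta$ by at least $s_w$. Since $\varphi$ increases
with the row and $\beta$ increases with the column, \eqref{eq:dual} shows that
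every term has weight at most
\begin{equation}\label{eq:bound}
\sum_{a\in\ba}\alpha(a)+\sum_{b\in\bb}\beta(b)-\sum_{w\in\kappa}s_w .
\end{equation}

\emph{Step 3: the case of equality.} Take $\ba'=\ba$ and $\bb'=\bb$. A term has
weight \eqref{eq:bound} if and only if every jump of length $w$ starts in
$\Omega_w$ and every final entry lies in $C$.

The column of the last occurrence of $x_q$ can then jump only to columns of
earlier occurrences of $x_q$. If $x_q$ occurs $e_q$ times in $C$, this column
makes at most $e_q-1$ jumps. The total number of jumps is
$\ell(\kappa)=\sum_q(e_q-1)$. So each column visits every occurrence of its
variable in turn and ends at the first one. It must then be matched with the row
of that occurrence.

Conversely, this choice of jumps and matching satisfies the conditions for
equality. So exactly one term has weight \eqref{eq:bound}, and that term is
$\pm x_1\cdots x_D$. Both assertions follow.
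\end{proof}

\begin{example}\label{ex:winding}
Let $n=N=3$, let $(A,B)=(3,9)$, and consider the antidiagonal
\[
(3,3),\ (2,7),\ (1,8),\ (-3,9).
\]
It carries $z^{(0)}_{33}$, $z^{(2)}_{21}$, $z^{(2)}_{12}$ and again
$z^{(0)}_{33}$, so the product of its entries is not squarefree. The two
occurrences of $z^{(0)}_{33}$ differ by $\tau^2$. Merging them gives
$\ba=(1,2,3)$, $\bb=(7,8,9)$ and $\kappa=\{2\}$. The twisted minor is the
coefficient of $y_2$ in
\[
\det\bigl(M_2+y_1M_1+(y_1^2+y_2)M_0\bigr),
\]
which is $\tr(M_0\adj M_2)$. It vanishes when $\rank_M(3,9)\le3$, and its leading
monomial is $z^{(0)}_{33}z^{(2)}_{21}z^{(2)}_{12}$.
\end{example}

\subsection{Restricting to monic matrices}

The monomial $x_1\cdots x_D$ may contain deep variables that vanish on $\cS$. We
use the group $\cB$ to get around this.

\begin{corollary}\label{cor:nonface}
If $F\notin\Delta_r$, then the leading monomial of some element of $\cG_r$ divides
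$z_F$.
\end{corollary}

\begin{proof}
Choose $(A,B)$ with $\rho_F(A,B)>r(A,B)$, and construct $\ba,\bb,\kappa$ as above.
Let $\mu$ be the low part of $x_1\cdots x_D$. It divides $z_F$. By Proposition
\ref{prop:lead},
\[
P_{\ba,\bb,\kappa}=\mu Q+(\text{terms whose low part is}\prec\mu),
\]
where $Q$ is a nonzero polynomial in the deep variables.

A matrix in $\Mat_n(\mathcal O)$ has the form $gh$ with $(g,h)\in\cB$ whenever the
leading principal minors of its constant term are nonzero. This is a dense
condition, so we may choose $(g,h)\in\cB$ with $Q(t^Ngh)\ne0$.

Now regard $P_{\ba,\bb,\kappa}(gMh)$, for $M\in\cS$, as an element of $R$. Each
low entry of $gMh$ is a nonzero multiple of the corresponding variable plus a
combination of smaller variables. Each deep entry is the corresponding entry of
$t^Ngh$ plus a linear form in the low variables. Therefore $\mu$ occurs in
$P_{\ba,\bb,\kappa}(gMh)$ with nonzero coefficient.

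The action of $\cB$ commutes with multiplication by scalar power series. By the
Cauchy--Binet formula, $P_{\ba,\bb,\kappa}(gMh)$ is thus a linear combination of
the $\overline P_{\ba',\bb',\kappa}$ with $\ba'\le\ba$ and $\bb'\le\bb$. So $\mu$
occurs in one of these, which lies in $\cG_r$ by \eqref{eq:count}. That element is
homogeneous, and all its monomials are $\preceq\mu$ by Proposition
\ref{prop:lead}. Its leading monomial is therefore $\mu$.
\end{proof}

\section{The standard monomials}\label{sect:standard}

We now prove that $LT(I_r)\subseteq I_{\Delta_r}$. The induction removes the
smallest variable of a face $F$. To carry it out, we need to know that this
variable is a nonzerodivisor on the coordinate ring of $V_{\rho_F}$.

\subsection{Periodic permutations}

A \emph{periodic permutation} is an injective map $u:\ZZ\to\ZZ$ such that
$u(a+n)=u(a)-n$ for all $a$, and $u(a)\ge1$ for $a\in[n]$. The second condition
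says that the cells $(a,u(a))$ have nonnegative level. Put
\[
r_u(a,b)=|\{a'\le a\mid u(a')\le b\}|.
\]
There is a matrix $M_u$ for which $H(M_u)$ has ones in the cells $(a,u(a))$ and
zeros elsewhere. It satisfies $\rank_{M_u}=r_u$.

\begin{lemma}\label{lem:perm}
For every set $F$ of low variables, $\rho_F=r_u$ for some periodic permutation
$u$.
\end{lemma}

\begin{proof}
Write $\rho=\rho_F$. Corner paths for $(a-1,b)$ and for $(a,b-1)$ must meet.
Exchanging their tails gives corner paths for $(a,b)$ and $(a-1,b-1)$. Hence
\[
\rho(a-1,b)+\rho(a,b-1)\le\rho(a,b)+\rho(a-1,b-1).
\]
So the difference $\rho(a,b)-\rho(a-1,b)$, which is $0$ or $1$, is nondecreasing
in $b$. It is $0$ on cells of negative level. Let $u(a)$ be the first $b$ at which
it equals $1$, or $\infty$ if there is none. Then $\rho=r_u$ and $u(a+n)=u(a)-n$,
and $u(a)\ge1$ for $a\in[n]$. No finite value of $u$ is repeated, because
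$\rho(a,b)-\rho(a,b-1)\le1$.

It remains to see that $u$ is finite. Cells of nonnegative level have coordinate
sum at least $2$. If $u$ were infinite on a residue class modulo $n$, we would
therefore have $\rho(a,b)\le(1-1/n)(a+b)+1$ for large $a+b$. But $\widehat F$
contains every cell whose coordinate sum is large, so $\rho(a,b)\ge a+b-c$ for a
constant $c$. This is a contradiction.
\end{proof}

Suppose $L$ exceeds the levels of all the cells $(a,u(a))$. At a cell $(a,b)$ of
level at least $L$ we have $r_u(a,b)=r_u(a-1,b)+1$, so the rank condition there
follows from the one at $(a-1,b)$. Hence $X_{r_u}$ is the preimage of a closed
subset of $\Mat_n(\mathcal O/t^L)$. We call $X_{r_u}$ irreducible if that subset
is; this does not depend on $L$.

The next lemma is the usual induction on weak order, as in \cite{KM}, with one
additional move that rotates the rows.

\begin{lemma}\label{lem:irred}
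For every periodic permutation $u$, the set $X_{r_u}$ is irreducible.
\end{lemma}

\begin{proof}
We induct on $u(1)+\dots+u(n)$, and then on the number of pairs $i<j$ in $[n]$
with $u(i)<u(j)$.

Case 1: $u(a)<u(a+1)$ for some $1\le a<n$. Form $u'$ by exchanging these two
values, periodically. Then $r_{u'}\le r_u$, the two functions agree outside the
rows congruent to $a$ modulo $n$, and
\begin{align*}
r_u(a,b)&=\min\{r_u(a-1,b)+1,\ r_u(a+1,b)\},\\
r_{u'}(a,b)&=\max\{r_u(a-1,b),\ r_u(a+1,b)-1\}.
\end{align*}
Let $\GL_2(\kk)$ act on rows $a$ and $a+1$ of $M$. It preserves the ranks in rows
not congruent to $a$. By the first equation, it preserves $X_{r_u}$. We claim that
$X_{r_u}=\GL_2(\kk)\cdot X_{r_{u'}}$, which proves irreducibility by induction.

Given $M\in X_{r_u}$, let $E_b\subseteq\kk^2$ be the space of linear combinations
of rows $a$ and $a+1$ of $H(M)$ that, on the columns up to $b$, lie in the span of
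the earlier rows. These spaces decrease with $b$ and equal $\kk^2$ for $b\ll0$. So
some nonzero vector lies in every nonzero $E_b$. Act by $\GL_2(\kk)$ to make this
combination the new row $a$. Then
\[
\rank_M(a,b)=\begin{cases}\rank_M(a-1,b)&\text{if }E_b\ne0,\\
\rank_M(a+1,b)-1&\text{if }E_b=0.\end{cases}
\]
By the second equation, the new matrix is in $X_{r_{u'}}$.

Case 2: $u(1)>n$. Then $r_u(1,n)=0$, so the first row of every $M\in X_{r_u}$ is
divisible by $t$. Divide that row by $t$ and move it to the bottom. This is a
linear isomorphism from the matrices with first row divisible by $t$ onto
$\Mat_n(\mathcal O)$, and it shifts $H(M)$ north by one row. It carries $X_{r_u}$
onto $X_{r_{u'}}$, where $u'(a)=u(a+1)$. The sum for $u'$ is smaller by $n$, so
induction applies.

Case 3: neither case holds. Then $u(a)=n+1-a$ for all $a$, and
$r_u(a,b)=\max\{0,a+b-n\}$. So $X_{r_u}$ is the linear space on which $H(M)$
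vanishes in all cells with $a+b\le n$.
\end{proof}

\subsection{Removing a corner}

\begin{lemma}\label{lem:corner}
Let $F$ be nonempty, with smallest variable $z$. Every variable smaller than $z$
vanishes on $X_{\rho_F}$, and $z$ does not vanish identically on any irreducible
component of $V_{\rho_F}$.
\end{lemma}

\begin{proof}
The function $\iota$ increases to the south and to the east. So $\rho_F$ is $0$ at
each cell whose variable is smaller than $z$, which gives the first assertion.

Let $(a,b)$ carry $z$, and write $\rho_F=r_u$ by Lemma \ref{lem:perm}. We have
$\rho_F(a,b)=1$ and $\rho_F(a-1,b)=\rho_F(a,b-1)=0$. Hence $u(a)=b$ and
$z(M_u)=1$. Take $L>N$ large, and let $X$ be the image of $X_{\rho_F}$ in
$\Mat_n(\mathcal O/t^L)$. By Lemma \ref{lem:irred}, the set $\{z\ne0\}$ is dense
in $X$. By the first assertion, it is also stable under $\cB$.

Let $\cB_L$ be the image of $\cB$ modulo $t^L$, and consider
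\[
\pi:\cB_L\times\cS\to\Mat_n(\mathcal O/t^L),\qquad(g,h,M)\mapsto gMh.
\]
We claim that $\pi$ is smooth. By equivariance, it suffices to show that its
differential at each point $(1,1,M)$ is surjective. The image of the differential
consists of the matrices $UM+MU'+E$ with $U(0)$ lower triangular, $U'(0)$ upper
triangular, and $\deg E<N$. Since $M$ is monic, every polynomial matrix can be
written as $UM+E$ with $\deg E<N$ and $U$ unrestricted. If $U'$ is the strictly
upper triangular part of $U(0)$, then $U'M-MU'$ has degree less than $N$, and
\[
UM+E=(U-U')M+MU'+(E+U'M-MU').
\]
This proves the claim.

In particular $\pi$ is open, and so is its restriction
$\pi^{-1}(X)=\cB_L\times V_{\rho_F}\to X$. The preimage of a dense set under an
open map is dense. Therefore $\{z\ne0\}$ is dense in $V_{\rho_F}$.
\end{proof}

\begin{theorem}\label{thm:face}
For every set $F$ of low variables, $V_{\rho_F}$ has an irreducible component $Y$
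such that no monomial in the variables of $F$ lies in $LT(I(Y))$.
\end{theorem}

\begin{proof}
We induct on $|F|$. Suppose $F=\emptyset$. The nonzero entries of
$H(t^N\mathrm{Id})$ are deep. The set of deep cells is closed under moving south
and east. So any deep cells in distinct rows and columns can be rearranged into a
deep antidiagonal using the same rows and columns. Hence
$t^N\mathrm{Id}\in V_{\rho_\emptyset}$. Any component $Y$ will do, since
$1\notin LT(I(Y))$.

Now let $z$ be the smallest variable of $F$, and put $F'=F\setminus\{z\}$. Let
$Y'$ be the component of $V_{\rho_{F'}}$ given by induction. As
$\rho_{F'}\le\rho_F$, some component $Y$ of $V_{\rho_F}$ contains $Y'$. The ideal
$I(Y)$ is a homogeneous prime. By Lemma \ref{lem:corner}, it contains every
variable smaller than $z$, and it does not contain $z$.

Suppose that a homogeneous $f\in I(Y)$ has leading monomial $z^e\nu$, where $\nu$
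is a monomial in the variables of $F'$. We may delete from $f$ all terms that
involve a variable smaller than $z$. By the definition of $\succ$, every remaining
term is divisible by $z^e$. Then $f/z^e\in I(Y)\subseteq I(Y')$ has leading
monomial $\nu$. This contradicts the choice of $Y'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $F\in\Delta_r$, then $V_{\rho_F}\subseteq V_r$. By Theorem \ref{thm:face}, no
monomial in the variables of $F$ lies in $LT(I_r)$. Together with Corollary
\ref{cor:nonface} and Lemma \ref{lem:vanish}, this gives
\[
LT(I_r)\subseteq I_{\Delta_r}\subseteq(LT(f)\mid f\in\cG_r)\subseteq LT(I_r).
\qedhere
\]
\end{proof}

\section{Nilpotent orbits and jets}\label{sect:apps}

\subsection{Nilpotent orbit closures}

Take $N=1$ and $M=Z+t\,\mathrm{Id}$, with $Z=(z_{ij})$. The cokernel of $M$ on
$(\mathcal O/t^k)^n$ is $\kk^n/Z^k\kk^n$, so
\[
\rank_M(n,kn)=(k-1)n+\rank Z^k.
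\]
Given integers $r_1,\dots,r_n\ge0$, put $r(n,kn)=(k-1)n+r_k$ for $k\in[n]$, and
put $r=\infty$ elsewhere. Then
\[
V_r=\{Z\mid\rank Z^k\le r_k\text{ for all }k\in[n]\}.
\]
If $r_k=\rank J^k$ for a nilpotent matrix $J$, this is the closure of the
conjugacy class of $J$, by the Gerstenhaber--Hesselink theorem \cite{Hes}.

For an antidiagonal $C$ of $Z$, let $\operatorname{top}(C)$ be its smallest row
index and $\operatorname{left}(C)$ its smallest column index. Both are $n+1$ if
$C$ is empty.

\begin{corollary}\label{cor:nilpotent}
With $r$ as above, $\cG_r$ is a Gr\"obner basis of the ideal of
$\{Z\mid\rank Z^k\le r_k\text{ for all }k\in[n]\}$, and the initial ideal is
squarefree. A monomial with support $F$ is standard if and only if
\[
\sum_{l=1}^k|C_l|-\sum_{l=1}^{k-1}
\Bigl(n+1-\min\{\operatorname{top}(C_l),\operatorname{left}(C_{l+1})\}\Bigr)\le r_k
\]
for all $k\in[n]$ and all antidiagonals $C_1,\dots,C_k\subseteq F$. The $C_l$ may
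be empty and may overlap.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:main}, we only have to compute $\rho_F(n,kn)$. Number the
block rows of this corner from the south and its block columns from the west. The
block in position $(l,l)$ is a copy of $Z$, and the block in position $(l,l')$ is
deep when $l'>l$. Fix antidiagonals $C_l\subseteq F$ in the copies of $Z$, and put
\[
e_l=\min\{\operatorname{top}(C_l),\operatorname{left}(C_{l+1})\}-1.
\]
We can extend $\bigcup_lC_l$ to a longer antidiagonal by adding the antidiagonal
of the northwest $e_l\times e_l$ submatrix of each block $(l,l+1)$. It suffices to
show that no extension has more than $\sum_le_l$ deep cells.

For each $l<k$, mark the first $e_l$ rows of block row $l$ if
$\operatorname{top}(C_l)\le\operatorname{left}(C_{l+1})$. Otherwise, mark the
first $e_l$ columns of block column $l+1$. Consider a deep cell of an extension,
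lying in block $(l,l')$. It is north of $C_l$ and west of $C_{l'}$, and $C_{l''}$
is empty for $l<l''<l'$. If $l'=l+1$, the cell lies in a marked row or column. If
$l'>l+1$, then $C_{l+1}$ is empty, so rows were marked for $l$, and the cell lies
in one of them. Each marked line contains at most one cell of an antidiagonal,
which gives the bound.
\end{proof}

Nilpotent orbit closures are Cohen--Macaulay \cite{KP,MvdK}, and this property
passes to squarefree initial ideals \cite{CV}. So the complex $\Delta_r$ of a
nilpotent orbit closure is Cohen--Macaulay, and in particular pure. Multidegrees
are additive and are preserved by Gr\"obner degeneration \cite{KM}. Hence the
class of the orbit closure, equivariant for scaling and for conjugation by
diagonal matrices, has the positive expansion
\[
\sum_{F\text{ a facet of }\Delta_r}\ \prod_{z_{ij}\notin F}(\hbar+x_i-x_j).
\]

\begin{example}
Let $n=3$ and $(r_1,r_2,r_3)=(1,0,0)$, which gives the minimal nilpotent orbit.
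The condition for $k=1$ excludes antidiagonals of size two. The condition for
$k=2$, with $C_1=\{z_{3j}\}$ and $C_2=\{z_{i3}\}$, excludes $z_{3j}z_{i3}$. When
$i=j=3$, the two antidiagonals overlap and $z_{33}$ itself is excluded. The
corresponding twisted minor is the coefficient of $y_1$ in
$\det(\mathrm{Id}+y_1Z)$, which is $\tr Z$. The facets are the six lattice paths
that run south and east from $z_{11}$ to $z_{23}$ or to $z_{32}$. Each has four
cells, so the variety has dimension $4$ and degree $6$.
\end{example}

\subsection{Jets of determinantal varieties}

Let $p\le q\le n$. The jets of order $N-1$ of $p\times q$ matrices are the
matrices over $\mathcal O/t^N$. We identify them with the points of $\cS$ at which
$z^{(s)}_{ij}=0$ whenever $i>p$ or $j>q$. Let $R'\subseteq R$ be the polynomial
ring in the remaining variables.

By Smith normal form, the orbits of
$\GL_p(\mathcal O/t^N)\times\GL_q(\mathcal O/t^N)$ are represented by the diagonal
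matrices with entries $t^{\lambda_1},\dots,t^{\lambda_p}$, where
$0\le\lambda_1\le\dots\le\lambda_p\le N$. The closure order on these orbits is the
domination order \cite{Doc}. In terms of ranks, the closure $W_\lambda$ of the
orbit of $\lambda$ is defined by
\[
\rank_M(n,kn)\le r(n,kn):=\sum_{i=1}^p\max\{0,k-\lambda_i\}\qquad(1\le k\le N).
\]
Put $r=\infty$ elsewhere. A jet scheme of a generic determinantal variety is
supported on a finite union of orbits of this connected group. So each of its
irreducible components, with the reduced structure, is some $W_\lambda$. For the
matrices of rank at most $d$, the principal component has $\lambda_i=0$ for
$i\le d$ and $\lambda_i=N$ for $i>d$.

\begin{corollary}\label{cor:jets}
The twisted minors in $\cG_r$, with the variables outside $R'$ set to zero, form a
Gr\"obner basis of the prime ideal of $W_\lambda$ in $R'$. The initial ideal is
the radical of the ideal generated by the products of the entries along the
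antidiagonals of size $r(n,kn)+1$ in the block Hankel matrices
\[
\begin{bmatrix}0&\cdots&0&M_0\\0&\cdots&M_0&M_1\\\vdots&&\vdots&\vdots\\
M_0&\cdots&M_{k-2}&M_{k-1}\end{bmatrix},\qquad1\le k\le N,
\]
where each $M_s$ is a generic $p\times q$ matrix.
\end{corollary}

\begin{proof}
These corners contain no deep cells, so the radical in the statement is
$I_{\Delta_r}\cap R'$. Setting the variables outside $R'$ to zero replaces rows
and columns of $H(M)$ by zeros, which cannot raise ranks. It therefore maps $V_r$
into $W_\lambda$. Hence $I(W_\lambda)\subseteq I_r\cap R'$, and Theorem
\ref{thm:main} gives $LT(I(W_\lambda))\subseteq I_{\Delta_r}\cap R'$.

Conversely, each minimal monomial generator of $I_{\Delta_r}\cap R'$ is the
leading monomial of an element of $\cG_r$. Setting the variables outside $R'$ to
zero keeps this leading monomial. The result vanishes on $W_\lambda$, because
$W_\lambda\subseteq V_r$.
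\end{proof}

For instance, the polynomial $\tr(M_0\adj M_2)$ of Example \ref{ex:winding}
belongs to this Gr\"obner basis for the principal component of the second order
jets of $3\times3$ matrices of rank at most one.

\begin{thebibliography}{MWY21}

\bibitem[CXZ25]{CXZ} Y.~Chen, Y.~Xu, and H.~Zuo, \emph{Hilbert series of second
order jets of determinantal varieties}, arXiv:2507.00681.

\bibitem[CV20]{CV} A.~Conca and M.~Varbaro, \emph{Square-free Gr\"obner
degenerations}, Invent. Math. 221 (2020).

\bibitem[DP81]{DP} C.~De Concini and C.~Procesi, \emph{Symmetric functions,
conjugacy classes and the flag variety}, Invent. Math. 64 (1981).

\bibitem[Doc13]{Doc} R.~Docampo, \emph{Arcs on determinantal varieties}, Trans.
Amer. Math. Soc. 365 (2013).

\bibitem[ES89]{ES} D.~Eisenbud and D.~Saltman, \emph{Rank varieties of matrices},
in Commutative Algebra, MSRI Publ. 15, Springer, 1989.

\bibitem[EH24]{EH} B.~Elek and D.~Huang, \emph{A Gr\"obner basis for
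Kazhdan--Lusztig ideals of the flag variety of affine type A}, Adv. Math. (2024).

\bibitem[GJS14]{GJS} S.~R.~Ghorpade, B.~Jonov, and B.~A.~Sethuraman,
\emph{Hilbert series of certain jet schemes of determinantal varieties}, Pacific
J. Math. 272 (2014).

\bibitem[Hes76]{Hes} W.~Hesselink, \emph{Singularities in the nilpotent scheme of
a classical group}, Trans. Amer. Math. Soc. 222 (1976).

\bibitem[HE71]{HE} M.~Hochster and J.~A.~Eagon, \emph{Cohen--Macaulay rings,
invariant theory, and the generic perfection of determinantal loci}, Amer. J.
Math. 93 (1971).

\bibitem[Jon11]{Jon} B.~Jonov, \emph{Initial complex associated to a jet scheme of
a determinantal variety}, J. Pure Appl. Algebra 215 (2011).

\bibitem[Kle23]{Kle} P.~Klein, \emph{Diagonal degenerations of matrix Schubert
varieties}, Algebr. Comb. 6 (2023); arXiv:2008.01717.

\bibitem[KR21]{KR} P.~Klein and J.~Rajchgot, \emph{Geometric vertex decomposition
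and liaison}, Forum Math. Sigma 9 (2021).

\bibitem[Knu09]{Knu09} A.~Knutson, \emph{Frobenius splitting, point-counting, and
degeneration}, arXiv:0911.4941.

\bibitem[Knu22]{Knu22} A.~Knutson, \emph{Schubert polynomials, pipe dreams,
equivariant classes, and a co-transition formula}, in Facets of Algebraic
Geometry, Cambridge Univ. Press, 2022.

\bibitem[KM05]{KM} A.~Knutson and E.~Miller, \emph{Gr\"obner geometry of Schubert
polynomials}, Ann. of Math. 161 (2005).

\bibitem[KS05a]{KS1} T.~Ko\v{s}ir and B.~A.~Sethuraman, \emph{Determinantal
varieties over truncated polynomial rings}, J. Pure Appl. Algebra 195 (2005).

\bibitem[KS05b]{KS2} T.~Ko\v{s}ir and B.~A.~Sethuraman, \emph{A Groebner basis for
the $2\times2$ determinantal ideal mod $t^2$}, J. Algebra 292 (2005).

\bibitem[KP79]{KP} H.~Kraft and C.~Procesi, \emph{Closures of conjugacy classes of
matrices are normal}, Invent. Math. 53 (1979).

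\bibitem[LS24]{LS} A.~R.~Linshaw and B.~Song, \emph{Standard monomials and
invariant theory for arc spaces I: general linear group}, Commun. Contemp. Math.
(2024).

\bibitem[MP24]{MP} E.~Marberg and B.~Pawlowski, \emph{Ideal transition systems},
arXiv:2412.17320.

\bibitem[MvdK92]{MvdK} V.~B.~Mehta and W.~van der Kallen, \emph{A simultaneous
Frobenius splitting for closures of conjugacy classes of nilpotent matrices},
Compositio Math. 84 (1992).

\bibitem[MWY21]{MWY} D.~Muthiah, A.~Weekes, and O.~Yacobi, \emph{On a conjecture
of Pappas and Rapoport about the standard local model for $GL_d$}, J. Reine Angew.
Math. 772 (2021).

\bibitem[SS01]{SS} F.~Sottile and B.~Sturmfels, \emph{A sagbi basis for the
quantum Grassmannian}, J. Pure Appl. Algebra 158 (2001).

\bibitem[Str87]{Str} E.~Strickland, \emph{On the variety of projectors}, J.
Algebra 106 (1987).

\bibitem[Wey89]{Wey} J.~Weyman, \emph{The equations of conjugacy classes of
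nilpotent matrices}, Invent. Math. 98 (1989).

\bibitem[XZ26]{XZ} Y.~Xu and H.~Zuo, \emph{Hilbert series of jet schemes of
determinantal varieties}, arXiv:2611.40141.

\end{thebibliography}

\end{document}
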